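\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
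\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\tA}{\widetilde A}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\cl}{cl}

\title[Supersingular reduction for some curves of genus four]{Infinitely many primes of supersingular reduction for some curves of genus four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li, Mantovan, Pries, and Tang proved that the genus $4$ curve $y^5=x(x-1)(x-t)$ has infinitely many primes of basic reduction when its invariant $J(t)$ lies in $\QQ(\sqrt5)$ and satisfies conditions at $5$ and at infinity. We remove these conditions, obtain supersingular reduction, and control the primes modulo $5$. For every rational $J(t)$, there are infinitely many superspecial primes $p\equiv4\bmod5$. For every rational $t$, there are also infinitely many supersingular primes $p\equiv\pm2\bmod5$. In addition, for a positive proportion of imaginary quadratic fields $K$, every parameter $t\in K$ gives a curve with infinitely many supersingular primes.

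To do this, we use CM cycles contained in a single isogeny class, and apply the reciprocity law of the quartic extension $\QQ(\zeta_5)/\QQ$. The $p$-adic position of the CM points can then take over the role of a real embedding.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Infinitely many primes of supersingular reduction}

By a theorem of Elkies \cite{E1,E2}, an elliptic curve over a number field with a real place is supersingular at infinitely many primes. Analogues were found by Jao \cite{Jao} for rational points on certain modular curves, and by Sadykov \cite{Sad}, Baba--Granath \cite{BG}, and Chen \cite{ChenQM} for abelian surfaces with quaternionic multiplication.

Li, Mantovan, Pries, and Tang studied the genus $4$ curves
\begin{equation}\label{Efamily}
C_t\colon y^5=x(x-1)(x-t),\qquad t\neq0,1,
\end{equation}
which are classified by $J(t)=(t^2-t+1)^3/t^2(t-1)^2$. They proved \cite[Theorem~10.2]{LMPT} that $\Jac(C_t)$ has infinitely many primes of basic reduction, provided that $J(t)\in\QQ(\sqrt5)$, that $27/4-J(t)$ is totally positive, and that two conditions hold at the prime above $5$.

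The Newton polygons of this family fall into three cases, namely $p\equiv1$, $p\equiv4$, and $p\equiv\pm2\bmod5$ \cite[Example~2.6]{LMPT}. The basic polygon is $\mathrm{ord}^2\oplus\mathrm{ss}^2$ in the first case and is supersingular in the other two. The theorem just quoted does not say which case occurs.

In this paper we separate the three cases, and we also treat totally imaginary fields. The following is a special case of our main result, Theorem~\ref{Tmain}.

\begin{theorem}\label{Tintro}
Let $C_t$ be the curve \eqref{Efamily}.
\begin{enumerate}
\item If $J(t)\in\QQ$, then $C_t$ has superspecial reduction at infinitely many primes $p\equiv4\bmod5$.
\item If $t\in\QQ$, then $C_t$ also has supersingular reduction at infinitely many primes $p\equiv\pm2\bmod5$. It has basic reduction at only finitely many primes $p\equiv1\bmod5$.
\item Let $K$ be a quadratic field in which $2,3,7,23$, and $47$ are inert, such as $\QQ(\sqrt{-331})$. For every $t\in K-\{0,1\}$, the curve $C_t$ has supersingular reduction at infinitely many primes.
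\end{enumerate}
\end{theorem}

For $t\in\QQ$, this decides in each of the three cases whether there are infinitely many basic primes. Part (3) places no condition on $t$; in particular, $C_t$ need not be related to its complex conjugate. Theorem~\ref{Tmain} also gives infinitely many supersingular primes whenever $\QQ(J(t))$ has a real place, so it contains \cite[Theorem~10.2]{LMPT}.

\subsection{Review of the earlier proofs}

The proofs in \cite{E1} and \cite{LMPT} choose an auxiliary prime $\lambda$ and evaluate, at the given point, a polynomial whose roots have complex multiplication (CM) by $\sqrt{-\lambda}$. The roots pair up modulo $\lambda$, and the real roots determine the sign of the value. Quadratic reciprocity then yields a new prime factor which does not split in the CM extension. Because the CM field changes with $\lambda$, this splitting condition does not concern residues modulo $5$. Moreover, the sign carries no information over a totally imaginary field.

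\subsection{Strategy of the proof}

We keep the CM field equal to $F=\QQ(\zeta_5)$ and vary the conductor instead. Our cycles $Z(\fn)$ consist of abelian fourfolds isogenous to the square of the Jacobian of $y^5=x(1-x)$. These are supersingular at every prime $p\not\equiv0,1\bmod5$. Let $V$ be the value on $Z(\fn)$ of a rational function vanishing at $J(t)$. Given a finite set $S$ of primes, it suffices to choose $\fn$ so that the norm residue symbols of $V$, at $S$ and at infinity, have nontrivial product.

In Section~\ref{Sreal}, the conductor is a degree one prime of $\QQ(\sqrt5)$, and the nontrivial symbol comes from a real place.

In Section~\ref{Spadic}, the conductor is $r$ or $2r$, for a rational prime $r$ inert in $F$. The cycle is then defined over $\QQ$, so the symbols of the quartic extension $F/\QQ$ are available. At an odd prime $p$, only one point of the cycle contributes, and we can move this point $p$-adically by varying $r$. The symbol at $5$ has order $4$ when $t$ is rational. Its square therefore detects primes $p\equiv\pm2\bmod5$, and a nontrivial symbol can survive a quadratic extension of the ground field. This leads to parts (2) and (3) of Theorem~\ref{Tintro}.

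Part (1) requires showing that primes $p\equiv\pm2\bmod5$ cannot account for all the primes found in Section~\ref{Sreal}. In Section~\ref{Scount}, we attach a binary quadratic form to each such $p$, and prove with a sieve that these forms represent too few conductors.

\subsection{Related work}

\begin{remark}
The Euclid-style argument is due to Elkies. From \cite{LMPT} we take the description of the Shimura curve, its uniformization, and the idea of placing real CM points with Hecke's equidistribution theorem. The formulation in terms of a rational function evaluated on CM cycles appears in \cite{ChenSh}. The gluing construction of Section~\ref{Scycles} is the one familiar for elliptic curves from Frey--Kani \cite{FK}.
\end{remark}

\begin{remark}
Guo \cite{Guo} proved an analogue of the theorem of \cite{LMPT} for $y^7=x(x-1)(x-t)$. Chen \cite{ChenM,ChenSh} treated a class of Shimura curves whose quaternion algebra is split at every finite place. These results require a real embedding. They do not apply to \eqref{Efamily}, whose quaternion algebra is ramified at $\sqrt5$ \cite{Tak}.
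\end{remark}

\begin{remark}
One expects infinitely many basic primes for every algebraic $t$, and we do not prove this. If $\zeta_5\in\QQ(t)$, then only finitely many degree one primes of $\QQ(t)$ are basic, by Lemma~\ref{Lnewton}, so that case seems to need a different idea. We also do not separate the classes $2$ and $3$ modulo $5$, or produce basic primes $p\equiv1\bmod5$ when $t$ is irrational. The first claim of Theorem~\ref{Tintro}(2) does not extend to all rational $J(t)$: it fails for $J(t)=0$, by Lemma~\ref{Lnewton}(3).
\end{remark}

\subsection{Table of contents}\mbox{}

\tableofcontents

\section{The family of curves and the Shimura curve}\label{Sfamily}

\subsection{Notation}

Fix $\Qbar\subset\CC$, and write $G_L=\Gal(\Qbar/L)$. Let $\zeta=e^{2\pi i/5}$. Let $F=\QQ(\zeta)$ and $F_0=\QQ(\sqrt5)\subset\RR$, with rings of integers $\cO$ and $\cO_0$. Let $\sigma_a$ be the automorphism $\zeta\mapsto\zeta^a$. Set
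\[
u=(1+\sqrt5)/2,\qquad \beta=\zeta-\zeta^{-1},\qquad c=27/4,
\]
so that $\beta^2=-u\sqrt5$. Both $\cO$ and $\cO_0$ are principal ideal domains, and $\cO^\times=\mu_{10}\times u^{\ZZ}$. Every nonzero ideal of $\cO_0$ has a totally positive generator, unique up to the square of a unit. We call a rational prime $p$ \emph{inert} if $p\equiv\pm2\bmod5$.

An \emph{$\cO$-variety} is a principally polarized abelian variety with an action of $\cO$, on which the Rosati involution is complex conjugation. Isomorphisms respect both structures. We write $x^\dagger$ for the dual of a homomorphism $x$. A tilde denotes geometric reduction at a chosen place.

Let $\tau$ be the automorphism $y\mapsto\zeta y$ of a curve $y^5=g(x)$. Let $A_0/\QQ$ be the Jacobian of $y^5=x(1-x)$. It becomes an $\cO$-variety $A_1$ if $\zeta$ acts by $\tau$, and an $\cO$-variety $A_2$ if $\zeta$ acts by $\tau^2$. Their CM types are $\{\sigma_1,\sigma_2\}$ and $\{\sigma_2,\sigma_4\}$. The surface $A_0$ has good reduction outside $5$, and is supersingular at every $p\not\equiv0,1\bmod5$. If $p$ is inert, its Frobenius endomorphism satisfies $\Fr^4=-p^2$.

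We let $\zeta$ act on $\Jac(C_t)$ by $\tau^2$. Then $\Jac(C_t)$ and $A_1\times A_2$ both have signature $(1,2,0,1)$. For $\sigma\in G_\QQ$ and an $\cO$-variety $A$, we let $a\in\cO$ act on $A^\sigma$ by the conjugate of the endomorphism $\sigma^{-1}(a)$. Thus $\Jac(C_t)^\sigma=\Jac(C_{\sigma t})$ and $A_i^\sigma=A_i$, and $\sigma$ acts semilinearly on points.

If $g$ is separable of degree $2$ or $3$, the kernel of $\beta$ on the Jacobian of $y^5=g(x)$ is spanned over $\FF_5$ by the classes $(b,0)-\infty$ with $g(b)=0$. The only relation is that their sum is zero \cite[Section~3]{Sch}. Finally,
\begin{equation}\label{Em}
4J(t)-27=m(t)^2,\qquad m(t)=\frac{(t+1)(2t-1)(t-2)}{t(t-1)},
\end{equation}
and $m(1-t)=m(1/t)=-m(t)$.

\subsection{The Shimura curve}

The next result is due to Shimura \cite{Shi} and Li--Mantovan--Pries--Tang \cite[Lemmas~2.2 and 2.4, Section~9.1]{LMPT}.

\begin{proposition}\label{Pmoduli}
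The complex $\cO$-varieties of signature $(1,2,0,1)$ are classified by a point $z\in\PP^1(\CC)$. Writing them as $A(z)$, one has $A(J(t))=\Jac(C_t)$ and $A(\infty)=A_1\times A_2$. The induced morphism from $\PP^1$ to the coarse moduli space $\mathcal A_4$ is injective. For algebraic $z$, the reduction of $A(z)$ at a place not above $5$ depends only on the reduction of $z$.
\end{proposition}

\begin{lemma}\label{Laut}
In characteristic $0$ or $p\geq7$, the group $\Aut A(z)$ is $\mu_{10}\times\mu_{10}$ if $z=\infty$, is $\mu_{10}\times\ZZ/2$ if $z=c$, is $\mu_{10}\times\ZZ/3$ if $z=0$, and is $\mu_{10}$ otherwise.
\end{lemma}

\begin{proof}
The factors $A_1$ and $A_2$ are indecomposable as polarized varieties and have different types. This gives the case $z=\infty$. The curve $C_t$ is trigonal of genus $4$, hence not hyperelliptic. By Torelli's theorem, an automorphism of $\Jac(C_t)$ is $\pm1$ times an automorphism of $C_t$ commuting with $\tau$. The latter covers an affine transformation of the $x$-line preserving $\{0,1,t\}$, and the result follows.
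\end{proof}

\subsection{Basic reduction}

\begin{lemma}\label{Lnewton}
Let $p\geq7$, let $g\in\FF_p[x]$ be a separable cubic, and let $A$ be the Jacobian of $C\colon y^5=g(x)$, with invariant $J$.
\begin{enumerate}
\item If $p\equiv1\bmod5$ and the discriminant of $g$ is a square, then $A$ is not basic.
\item If $p\equiv4\bmod5$ and $A$ is supersingular, then $A$ is superspecial. If also $J\neq0$, then $\#C(\FF_{p^2})=p^2+8p+1$.
\item If $p$ is inert and $J=0$, then $A$ is not supersingular.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Frobenius is $\cO$-linear. Let $\alpha,\alpha'$ be the roots of its characteristic polynomial over $F$. The $p$-divisible group has four factors of height $2$, with dimensions $1,2,0,1$. If $A$ is basic, all four are isoclinic, so $\alpha'/\alpha$ is a root of unity. Then $F(\alpha'/\alpha)$ is a cyclotomic field of degree at most $8$, hence unramified at $p$. Since the slope $1/2$ occurs, this field does not contain $\alpha$. As $\alpha+\alpha'\in F$, this forces $\alpha+\alpha'=0$. So Frobenius has trace zero on $A[\beta]$, which means that it acts on the roots of $g$ as a transposition.

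(2) The Dieudonn\'e module is a sum of two polarized pieces, one for each prime of $F_0$ above $p$. Each has the form $D=D_0\oplus D_1$, where $D_0$ and $D_1$ are dual to each other and are interchanged by $\mathsf F$ and $\mathsf V$. For the piece of signature $(2,0)$, the equality $\mathsf FD=\mathsf VD$ is immediate. For the piece of signature $(1,1)$, the images of $\mathsf F$ and $\mathsf V$ are lines in each $D_i/pD_i$. Since $\mathsf F$ is nilpotent modulo $p$, the two lines agree for one $i$, and by duality for both. Hence $A$ is superspecial.

It follows that $\Fr^2/p$ is an automorphism of the $\cO$-variety $A$. It commutes with $\Fr$, which inverts $\mu_5$. If $J\neq0$, it therefore has order at most $2$, by Lemma~\ref{Laut}. On $A[\beta]$ it acts as the negative of an even permutation of the roots. Thus $\Fr^2=-p$.

(3) The curve $y^5=x^3-1$ has CM by $\QQ(\zeta_{15})$. Its differentials $dx/y^2$, $dx/y^3$, $dx/y^4$, $x\,dx/y^4$ have characters $(1,3),(1,2),(1,1),(2,1)$ in $(\ZZ/3)^\times\times(\ZZ/5)^\times$. Exactly three of these lie in one coset of $\langle p\rangle$. By the Shimura--Taniyama formula, the slopes are $1/4$ and $3/4$.
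\end{proof}

\section{CM cycles in one isogeny class}\label{Scycles}

\subsection{Construction of the cycles}

Let $\fn$ be a squarefree ideal of $\cO_0$ whose prime factors are inert in $F$. Let $\nu$ be a totally positive generator, chosen in $\ZZ$ if possible. Put $K_0=\QQ$ if $\nu\in\ZZ$, and $K_0=F_0$ otherwise. Let
\[
U(\fn)=\{a\in(\cO/\fn)^\times: a\bar a=1\}.
\]
For a prime $\fr$, the group $U(\fr)$ is cyclic of order $N\fr+1$.

The module $A_i[\fn]$ is free of rank one over $\cO/\fn$. It is the kernel of $\nu$ times the principal polarization, so it carries a Weil pairing.

\begin{definition}
Let $\cH(\fn)$ be the set of $\cO$-linear isomorphisms $h\colon A_1[\fn]\to A_2[\fn]$ which invert the Weil pairing. Let $\rho_h\colon A_1\times A_2\to A_h$ be the quotient by the graph of $h$. The graph is maximal isotropic, so $A_h$ is an $\cO$-variety with $\rho_h^\dagger\rho_h=\nu$. Write $A_h=A(z_h)$, and define
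\[
Z(\fn)=\{z_h:h\in\cH(\fn)\}\subset\PP^1(\Qbar).
\]
\end{definition}

The norm map of an extension of finite fields is surjective, so $\cH(\fn)$ is a torsor under $U(\fn)$. The group $G_{K_0}$ acts on it, with $\sigma(ah)=\sigma(a)\sigma(h)$ and $z_{\sigma h}=\sigma z_h$.

\begin{lemma}\label{Ltorsor}
One has $z_h=z_{h'}$ if and only if $h'\in\mu_{10}h$. Also
\[
\Aut A_h=\{(\epsilon_1,\epsilon_2)\in\mu_{10}^2:\epsilon_1\equiv\epsilon_2\bmod\fn\}.
\]
In particular, $Z(1)=\{\infty\}$ and $Z(2)=\{c\}$, and the other cycles avoid $0$, $c$, and $\infty$.
\end{lemma}

\begin{proof}
Each $A_i$ embeds in $A_h$. There are no nonzero $\cO$-linear maps between $A_1$ and $A_2$, since their types differ. So an isomorphism $A_h\to A_{h'}$ restricts to automorphisms $\epsilon_i\in\mu_{10}$ of the $A_i$, with $h'=\epsilon_2\epsilon_1^{-1}h$. The converse is clear, and the last claim follows from Lemma~\ref{Laut}.
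\end{proof}

\subsection{The Galois action}

\begin{lemma}\label{Lgalois}
The action of $G_{K_0}$ on $\cH(\fn)$ is unramified outside $5\fn$. An inertia group of $G_F$ at a prime $\fr\mid\fn$ acts through the full factor $U(\fr)$. The group $G_F$ acts on $Z(\fn)$ through the ray class character $(x)\mapsto\bar x/x\in U(\fn)/\mu_{10}$ of modulus $\fn$.
\end{lemma}

\begin{proof}
By the main theorem of complex multiplication \cite{ST}, the Frobenius endomorphisms of $A_1$ and $A_2$ at a prime $(x)\nmid5$ of $F$ are $\epsilon_1(x)\,x\,\sigma_3(x)$ and $\epsilon_2(x)\,\bar x\,\sigma_3(x)$. Here $\epsilon_1,\epsilon_2$ are characters modulo a power of $5$, with values in $\mu_{10}$. So $G_F$ acts on $\cH(\fn)$ through the character $(x)\mapsto(\epsilon_2/\epsilon_1)(x)\,\bar x/x$. The claims follow from class field theory and Hilbert's Theorem 90.
\end{proof}

\begin{lemma}\label{Lsign}
Suppose $\fn\nmid2$. If $\sigma\in G_{K_0}$ satisfies $\sigma h=\pm\zeta^ah$, then $\sigma\sqrt{4z_h-27}=\pm\sqrt{4z_h-27}$, with the same sign.
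\end{lemma}

\begin{proof}
Choose an isomorphism $\alpha\colon A_h\to\Jac(C_t)$. A rational generator of $A_0[\beta]$ gives bases of $A_h[\beta]$ and $A_{\sigma h}[\beta]$. The roots $0$ and $1$ give bases of $\Jac(C_t)[\beta]$ and $\Jac(C_{\sigma t})[\beta]$. In these bases, $\alpha$ and $\alpha^\sigma$ have the same matrix. The isomorphism $(1,\pm\zeta^a)\colon A_h\to A_{\sigma h}$ has determinant $\pm1$. Composing, we obtain an isomorphism $\Jac(C_t)\to\Jac(C_{\sigma t})$ with this same determinant on the $\beta$-torsion.

Up to multiplication by $-1$, which has determinant $1$, it comes from an affine map $\{0,1,t\}\to\{0,1,\sigma t\}$. Its determinant is the sign of the resulting permutation. That sign is $m(\sigma t)/m(t)$, so \eqref{Em} completes the proof.
\end{proof}

\subsection{Reduction of the cycles}

\begin{notation}\label{Nvalue}
From now on, $\fn=s\fr$, where $s\in\{1,2\}$ and $\fr\nmid30$ is prime. Write $c_1=\infty$ and $c_2=c$, so that $Z(s)=\{c_s\}$.

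Let $j\in\Qbar-\{c\}$. Let $f\in K_0[X]$ be monic of degree $n\geq1$, with all its roots conjugate to $j$ over $K_0$. Define
\[
f_1(X)=\frac{f(X)}{(X-c)^n},\qquad f_2(X)=\frac{f(X)}{f(c)},\qquad V=V(\fn)=\prod_{z\in Z(\fn)}f_s(z)\in K_0.
\]
Note that $f_s(c_s)=1$. Let $S$ be a finite set of rational primes containing $2,3,5$, outside which $j-c$ is a unit. We always take $\fr$ not above $S$.
\end{notation}

\begin{lemma}\label{Lmodr}
At every place above $\fr$, every point of $Z(s\fr)$ reduces to $c_s$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lgalois}, an element of the inertia group sends $h$ to $-h$. So the closures of the graphs of $h$ and $-h$ have the same special fiber. Therefore $(1,-1)$ descends to an involution $\iota\neq\pm1$ of $\tA_h$. By Lemma~\ref{Laut}, the point $z_h$ reduces to $c_{s'}$ for some $s'\in\{1,2\}$.

The involution $\iota$ is trivial on $\tA_h[2]$ exactly when $s=1$, since this says that the $2$-adic Tate module is the sum of those of the two factors. The involutions other than $-1$ of $\tA(c_{s'})$ are induced by $\pm(1,-1)$. For the same reason, they are trivial on the $2$-torsion exactly when $s'=1$. Hence $s'=s$.
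\end{proof}

\begin{proposition}\label{Pmeet}
The number $V$ is nonzero. Let $\fp$ be a prime of $K_0$, not above $S$, with $v_\fp(V)\notin2n\ZZ$. Then $\fp\neq\fr$, and there are a point $z\in Z(\fn)$ and a place above $\fp$ at which $z$ and $j$ have the same reduction. If $v_\fp(V)$ is odd, then $z$ can be chosen to have odd degree over the completion of $K_0$.

If moreover $\fp$ lies above a prime $p\not\equiv1\bmod5$, then $A(j)$ is supersingular at this place.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lmodr}, each $f_s(z)$ is a unit above $\fr$. So $V\neq0$ and $\fp\neq\fr$. Extend $v_\fp$ to a valuation $w$ of $\Qbar$. By Lemmas~\ref{Lgalois} and \ref{Lsign}, the field $K_0(\sqrt{4z-27})$ is unramified above $\fp$. So $w(z-c)$ is an even integer, and $w(f_s(z))\equiv w(f(z))\bmod2n$.

If $w(z)<0$, then $w(f(z))=n\,w(z-c)\equiv0\bmod2n$. Hence some integral $z$ has $w(f(z))>0$. If $v_\fp(V)$ is odd, then some orbit of the decomposition group makes an odd contribution, and we take $z$ in that orbit. In either case $z$ is congruent to a root of $f$, which we move to $j$ by an element of $G_{K_0}$. The last claim holds by Proposition~\ref{Pmoduli}, because $A(z)$ is isogenous to $A_0^2$.
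\end{proof}

\section{Real CM points}\label{Sreal}

In this section $s=1$ and $\fr$ has degree one, so $K_0=F_0$. We find conductors for which the only nontrivial symbol of $V$, at $S$ or at infinity, is its sign.

\subsection{Complex uniformization}\label{Sunif}

We recall some facts from \cite[Sections~4 and 5]{LMPT}, in the disc model. Let $H$ be the Hermitian form $x\bar x-uy\bar y$ on $\cO^2$. Every $A(z)$ has homology $\cO^2$, with Riemann form the trace of a fixed multiple of $H$. Its complex structure is given by a negative line $\CC\cdot(\sqrt u\,\omega,1)$, where $|\omega|<1$. The resulting map $\pi\colon\omega\mapsto z$ is the quotient of the unit disc by the unitary group of $H$. It is branched over $c,0,\infty$, with indices $2,3,10$. One has $\pi(0)=\infty$, and there the coordinate axes are the homology groups of $A_1$ and $A_2$.

\begin{lemma}\label{Ldisc}
\mbox{}
\begin{enumerate}
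\item The map $\pi$ sends the real and imaginary diameters onto the two arcs of $\PP^1(\RR)$ joining $\infty$ to $c$.
\item If $a,b\in\cO$ and $a\bar a-ub\bar b$ is a totally positive generator of $\fr$, then $\pi(\sqrt u\,b/a)\in Z(\fr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is a form of \cite[Lemma~6.2]{LMPT}. The map $\omega\mapsto\bar\omega$ descends to an antiholomorphic involution fixing the three branch points, which must be complex conjugation. Also $\pi(-\omega)=\pi(\omega)$. So $\pi$ is real on both diameters. Their images leave $\infty$ in opposite directions, as $i^{10}=-1$. Each can turn back only at a point of even index, so each continues to $c$.

(2) Call the generator $\nu$. The matrix $\left(\begin{smallmatrix}\bar a&ub\\ \bar b&a\end{smallmatrix}\right)$ multiplies $H$ by $\nu$, and sends $0$ to $\omega=\sqrt u\,b/a$. It defines an isogeny $\rho\colon A_1\times A_2\to A(\pi(\omega))$ with $\rho^\dagger\rho=\nu$. The kernel is an isotropic line over $\cO/\fr$. Neither $A_i[\fr]$ is isotropic, so the kernel is the graph of an element of $\cH(\fr)$.
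\end{proof}

\subsection{Local norms}

Call $\fr$ \emph{admissible} if $\leg{d}{\fr}$ is the sign of $d$, for every $S$-unit $d$ of $F_0\subset\RR$. Taking $d=\beta^2$ and $d=-1$ shows that an admissible $\fr$ is inert in $F$, and that $q=N\fr$ satisfies $20\mid q+1$.

\begin{lemma}\label{Lrealnorm}
Suppose $\fr$ is admissible and $Z(\fr)$ has a real point. Then it has exactly two real points. Moreover, $V$ is a local norm from $F$ at every prime above $S$ and at the other real place of $F_0$.
\end{lemma}

\begin{proof}
The set $Z(\fr)$ is a torsor under $U(\fr)/\mu_{10}$, which is cyclic of even order. Complex conjugation inverts this group. Since it has a fixed point, it has exactly two.

The group $G_{F_0}$ permutes the two orbits of $U(\fr)^2$ on $Z(\fr)$ through a quadratic character $\kappa$. Splitting the product $V$ according to these orbits shows that $V$ is a norm from the extension defined by $\kappa$. Let $\chi$ be the ray class character of $F_0$ given on totally positive generators by $\leg{\cdot}{\fr}$. For $x\in\cO$ prime to $\fr$,
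\[
(\bar x/x)^{(q+1)/2}\equiv(x\bar x)^{(q-1)/2}\bmod\fr .
\]
By Lemma~\ref{Lgalois}, $\kappa$ and $\chi$ agree on $G_F$. So $\kappa$ is $\chi$ or $\chi\chi_F$, where $\chi_F$ is the character of $F/F_0$.

The units $-u$ and $u$ are negative only at the given real place and only at the other one, respectively. By admissibility, $\chi$ is nontrivial at the former, and is trivial at the latter and at all primes above $S$. But $\kappa$ is trivial at the given real place, because $Z(\fr)$ has a real point. Hence $\kappa=\chi\chi_F$, and $\kappa$ agrees locally with $\chi_F$ at the places in question.
\end{proof}

\subsection{Equidistribution of real CM points}

We use the following combination of the theorems of Hecke and Chebotarev; see \cite[Chapter~XV, \S5]{Lang} and \cite[Appendix to Chapter~I]{SerreAb}.

\begin{theorem}\label{Thecke}
Let $M$ be a number field, $\fm$ a nonzero ideal, and $M'$ the narrow ray class field modulo $\fm$. Let $\Omega$ be the cone spanned by a small open ball in $(M\otimes\RR)^\times$. The degree one primes of $M$ having a generator $\xi\in\Omega$ with $\xi\equiv1\bmod\fm$ form a set $\cP$ of positive natural density. For every finite Galois extension $M''/M$ containing $M'$, their Frobenius classes are equidistributed in one coset of $\Gal(M''/M')$.
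\end{theorem}

\begin{proposition}\label{Preal}
Suppose $j$ is real and $f$ is its minimal polynomial over $F_0$. Let $M=F_0(\sqrt u,\sqrt[4]5)$, and let $\fm$ be a high power of $\prod_{p\in S}p$. There is a set $\cP$ as in Theorem~\ref{Thecke} with the following property. If $\fr$ lies below a prime of $\cP$, then $\fr$ is admissible, and $v_\fp(V(\fr))$ is odd for some prime $\fp$ of $F_0$ which is inert in $F$ and not above $S$.
\end{proposition}

\begin{proof}
The function $f_1$ changes sign at $j$. So there are open intervals $I_+\subset(c,\infty)$ and $I_-\subset(-\infty,c)$ on which $f_1$ has constant and opposite signs.

The field $M$ has four real places, all above the given real place of $F_0$. Write $\xi_{\pm\pm}$ for the images of $\xi$, according to the signs of $\sqrt u$ and $\sqrt[4]5$. Let $\xi\equiv1\bmod\fm$ generate a degree one prime above $\fr$, with $\xi_{++}$ negative and the other three images positive. It is a local square above $S$. So Hilbert reciprocity for $(\xi,d)$ in $M$ shows that $\fr$ is admissible.

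The element $\nu=-uN_{M/F_0}(\xi)$ is a totally positive generator of $\fr$. Write the norms of $\xi$ to $F_0(\sqrt u)$ and $F_0(\sqrt[4]5)$ as $b_1+a_1\sqrt u$ and $b_2+a_2\sqrt[4]5$. They are congruent to $1$ modulo $\fm$, so $a_1,a_2,b_1,b_2\in\cO_0$. Then
\[
\nu=(ua_1)^2-ub_1^2=(\beta a_2)\overline{(\beta a_2)}-ub_2^2.
\]
Put $x_1=b_1/(a_1\sqrt u)$ and $x_2=b_2/(a_2\sqrt[4]5)$, which lie in $(-1,1)$. By Lemma~\ref{Ldisc}(2), the cycle $Z(\fr)$ contains $\pi(x_1)$ and $\pi(ix_2)$. Now
\[
\frac{x_1+1}{x_1-1}=\frac{\xi_{++}\xi_{+-}}{\xi_{-+}\xi_{--}},\qquad
\frac{x_2+1}{x_2-1}=\frac{\xi_{++}\xi_{-+}}{\xi_{+-}\xi_{--}},
\]
and on $M\otimes\RR$ the right hand sides take every pair of negative values. By Lemma~\ref{Ldisc}(1), we can choose $\Omega$ so that one of the two points lies in $I_+$ and the other in $I_-$.

By Lemma~\ref{Lrealnorm}, these are the only real points, so $V<0$. The same lemma and the reciprocity law for $F/F_0$ now give $\fp$.
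\end{proof}

\section{\texorpdfstring{$p$}{p}-adic CM points}\label{Spadic}

In this section $\fn=(sr)$, where $r\equiv13,17\bmod20$ is a rational prime. Thus $K_0=\QQ$. Since $r^2+1\equiv2\bmod4$, the cycle $Z=Z(sr)$ has odd cardinality.

For each prime $p$, fix an embedding $\Qbar\to\Qbar_p$, with decomposition group $G_p$. Let
\[
\psi_p\colon\QQ_p^\times\to\Gal(F/\QQ)\simeq\mu_4
\]
be the norm residue symbol. It is trivial if $p\equiv1\bmod5$, and its square is the Hilbert symbol $(\,\cdot\,,5)_p$. Throughout this section, $p\neq r$ and $p\not\equiv1\bmod5$.

\subsection{The points which contribute to the symbol}

Let $Z_p$ be the set of $z\in Z$ such that $\zeta\notin\QQ_p(z)$.

\begin{lemma}\label{LZp}
The set $Z_p$ is a single point $z_p\in\QQ_p$, unless $p=s=2$, when it is a single orbit of $U(2)$. In all cases, $\psi_p(V)=\psi_p\bigl(\prod_{z\in Z_p}f_s(z)\bigr)$.
\end{lemma}

\begin{proof}
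A point lies in $Z_p$ exactly when it is fixed by an element of $G_p$ inducing complex conjugation on $F$. Such an element inverts the odd order group $U(\fn)/\mu_{10}$, so it has exactly one fixed point on $Z$. Two such elements differ by an element of $G_p\cap G_F$.

Each prime of $F$ above $p$ has a generator $x$ with $\bar x=\pm x$. By Lemma~\ref{Lgalois}, the group $G_p\cap G_F$ acts trivially on $Z$, except that it acts through $U(2)$ when $p=s=2$. This describes $Z_p$, which is stable under $G_p$. Every other orbit of $G_p$ contributes to $V$ a norm from a field containing $\zeta$.
\end{proof}

\begin{lemma}\label{Ltheta}
In characteristic $p$, the $\cO$-module $\Hom_\cO(\tA_1,\tA_2)$ is free of rank one. It has a generator $\theta_p$ with the following properties.
\begin{enumerate}
\item The totally positive element $e_p=\theta_p^\dagger\theta_p$ of $\cO_0$ is a unit outside $p$, and $e_5=1$. If $p$ is inert, then $e_p=p$ and $\theta_p$ is defined over $\FF_p$.
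\item Some $\sigma\in G_p$ inducing complex conjugation on $F$ satisfies $\sigma\theta_p\sigma^{-1}\in\mu_{10}\theta_p$ on the torsion points of order prime to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rank is at most one, since $\End_\cO(\tA_i)=\cO$. An element of the module is an endomorphism $\theta$ of $\tA_0$ with $\theta\tau=\tau^2\theta$.

If $p\equiv2\bmod5$ take Frobenius, and if $p\equiv3\bmod5$ take Verschiebung. This is a generator, because $p$ is not divisible by $a\bar a$ for any nonunit $a\in\cO$.

If $p=5$, the inertia group acts on the prime-to-$5$ torsion through automorphisms of the polarized variety $\tA_0$ \cite[Section~2]{ST}. Let $\theta_5$ be the automorphism given by an element inducing $\sigma_2$ on $F$, and let $\sigma$ be the square of this element.

If $p\equiv4\bmod5$, then $\End^0(\tA_0)$ is central simple over $\QQ$, so the module is nonzero by the Skolem--Noether theorem. For $\ell\neq p$, its $\ell$-adic completion is saturated in the free rank one module $\Hom_\cO(T_\ell A_1,T_\ell A_2)$. So a generator $\theta_p$ has $p$-power degree. Its Frobenius conjugate is another generator with the same $e_p$, and hence lies in $\mu_{10}\theta_p$.
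\end{proof}

\begin{lemma}\label{Lsquare}
For every $z\in Z$, the number $(z-c)/r$ is a square in $\QQ(z)$.
\end{lemma}

\begin{proof}
The subgroup $U(\fn)^2$ has index $2$, contains $\mu_5$ and $U(s)$, and does not contain $-1$. Let $\kappa$ be the character by which $G_\QQ$ acts on $\cH(\fn)/U(\fn)^2=\cH(r)/U(r)^2$. By Lemma~\ref{Lsign}, the stabilizer of $z$ acts on $\sqrt{z-c}$ through $\kappa$. By Lemma~\ref{Lgalois}, $\kappa$ is ramified at $r$ and unramified outside $5r$. So it corresponds to $\QQ(\sqrt r)$ or $\QQ(\sqrt{5r})$.

Choose an odd inert prime $p$ which is a square modulo $r$, and $b\in\ZZ$ with $pb^2\equiv-1\bmod r$. Then $b\theta_p$ defines an element of $\cH(r)$ fixed by Frobenius at $p$. This excludes $\QQ(\sqrt{5r})$.
\end{proof}

\subsection{Moving the CM points}

\begin{proposition}\label{Pmove}
Fix $p$, $s$, and $s'\in\{1,2\}$, with $s'=1$ if $p=2$. Suppose that
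\[
s'r=a^2+e_pb^2,\qquad a,b\in\cO_0,\qquad p^k\mid b.
\]
As $k\to\infty$, uniformly in $r$, the points of $Z_p$ tend $p$-adically to $\infty$ if $s'=s$, and to $c$ if $s'\neq s$.
\end{proposition}

\begin{proof}
Write $\theta=\theta_p$. The elements $a,b$ are units modulo $s'r$, because $s'r$ is squarefree in $\cO_0$. The restriction $h_r$ of $a^{-1}b\theta$ to $A_1[r]$ lies in $\cH(r)$, as $a^{-2}b^2e_p\equiv-1$. If $p$ is odd, let $h_2\in\cH(2)$ be the restriction of $b_0\theta$ to $A_1[2]$, where $b_0\in\cO_0/2$ is the solution of $b_0^2e_p=1$. Note that $b_0=a^{-1}b$ when $s'=2$. If $p=2$, let $h_2\in\cH(2)$ be arbitrary. Put $h=h_r$ if $s=1$, and $h=(h_2,h_r)$ if $s=2$. By Lemmas~\ref{LZp} and \ref{Ltheta}(2), the points $z_h$ are exactly the points of $Z_p$.

Define an $\cO$-linear endomorphism of $\tA_1\times\tA_2$ by
\[
g(x,y)=(ax+b\theta^\dagger y,\ -b\theta x+ay).
\]
Then $g^\dagger g=s'r$, and the $r$-part of $\ker g$ is the graph of $h_r$. If $s'=2$, the $2$-parts of $\ker g$ and $\ker g^\dagger$ are both the graph of $h_2$.

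Fix a finite extension of $\QQ_p(\zeta)$ over which $A_0$ has good reduction and rational $2$-torsion. Let $W$ be the ring of integers of the completion of its maximal unramified extension. Given $k'$, Drinfeld's rigidity lemma \cite[Lemma~1.1.3]{Katz} says that $p^k\theta$ and $p^k\theta^\dagger$ lift uniquely to $W/p^{k'}$ for large $k$. So $g$ lifts. Its kernel is \'etale, hence is still as described. We compare $A_h$ with the expected limit over $W/p^{k'}$.

If $s=s'$, then $\ker g$ is the graph of $h$, so $g$ induces an isomorphism $A_h\simeq A_1\times A_2$.

If $(s,s')=(1,2)$, then $g$ maps the $2$-torsion into $\ker g^\dagger$. So $\rho_{h_2}g=2g'$ for an isogeny $g'$. It satisfies $g'^\dagger g'=r$ and has kernel the graph of $h$. Thus $A_h\simeq A_{h_2}=A(c)$.

If $(s,s')=(2,1)$, then $g$ carries the graph of $h_2$ onto the graph of some $h'\in\cH(2)$. For odd $p$, this holds because $g$ is an $\cO$-linear isometry of the $2$-torsion. For $p=2$, it holds for the closures of the graphs, because $g-a$ is divisible by $2$ once $k$ is large. Then $\rho_{h'}g$ induces $A_h\simeq A_{h'}=A(c)$.

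These isomorphisms respect the polarizations. Therefore the image of $z_h$ in $\mathcal A_4(W)$ is congruent modulo $p^{k'}$ to the image of $\infty$ or $c$, respectively. By Lemma~\ref{LZp}, all the points $z_h$ lie in one finite extension $L$ of $\QQ_p$. The map $\PP^1(L)\to\mathcal A_4(\Qbar_p)$ is a continuous injection of a compact space, and the result follows.
\end{proof}

\subsection{Choice of the conductor}

\begin{proposition}\label{Pchoose}
Let $k\geq1$, and let $\ell\in S$ be an odd inert prime. There are infinitely many primes $r\equiv13,17\bmod20$ such that:
\begin{itemize}
\item[(a)] $2r=a^2+b^2$, with $a,b\in\ZZ$ and $5^k\mid b$;
\item[(b)] for each $p\in S-\{5,\ell\}$ with $p\not\equiv1\bmod5$, one has $r=a^2+e_pb^2$, with $a,b\in\cO_0$ and $p^k\mid b$;
\end{itemize}
and such that any prescribed one of the following holds:
\begin{itemize}
\item[(c0)] condition {\rm(b)} also holds for $p=\ell$;
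\item[(c1)] (if $\ell\equiv1\bmod4$) $2r=a^2+\ell b^2$, with $a,b\in\cO_0$ and $\ell^k\mid b$;
\item[(c3)] (if $\ell\equiv3\bmod4$) $r$ is the norm of an ideal in a given class of the nonprincipal genus of $\QQ(\sqrt{-5\ell})$.
\end{itemize}
\end{proposition}

\begin{proof}
We find an element $\gamma\in G_\QQ$ to serve as the Frobenius of $r$, and apply Chebotarev's theorem.

Let $L_5$ be the ring class field of $\ZZ[5^ki]$. Condition (a) holds if $\gamma$ acts on $L_5$ as the class of the ideal of norm $2$. The extension $L_5/\QQ(i)$ is totally ramified at each prime above $5$. So we can choose such a $\gamma$ in an inertia group at $5$. It fixes $i$ and moves $\sqrt5\in L_5$, which gives $r\equiv13,17\bmod20$.

For $p\neq5$, let $L_p$ be the ring class field of $\cO_0[p^k\sqrt{-e_p}]$. Since totally positive units are squares, (b) holds at $p$ if the prime $r\cO_0$ splits completely in $L_p$. Its Frobenius is $\gamma^2$, which lies in an inertia group of $G_{F_0}$ above $5$. As $L_p/F_0$ is unramified at the finite primes not dividing $2p$, conditions (b) and (c0) hold.

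Let $I\subset G_\QQ$ be the closed normal subgroup generated by the inertia groups at $\ell$. Multiplying $\gamma$ by an element of $I$ does not affect (a) or (b). For (c1), choose $e\in\{\ell,5\ell\}$ with $e\equiv1\bmod8$. Let $L$ be the ring class field of $\ZZ[\ell^k\sqrt{-e}]$, and let $\gamma'$ be the class of the ideal of norm $2$. For (c3), let $L$ be the Hilbert class field of $\QQ(\sqrt{-5\ell})$, and let $\gamma'$ be the given class. In both cases we need $\gamma$ to restrict to $\gamma'$, and this can be arranged if they agree on $L^I$.

The group $\Gal(L/\QQ)$ is generalized dihedral. The image of $I$ is normal and is not contained in the class group, so it contains all squares. Thus $L^I$ lies in the genus field and is unramified at $\ell$. In case (c1), it follows that $L^I\subset\QQ(i,\sqrt5)$. The prime of $\QQ(\sqrt{-e})$ above $2$ splits on adjoining $i$ and is inert on adjoining $\sqrt5$, so $\gamma'$ agrees with $\gamma$ on $L^I$. In case (c3), $L^I=\QQ(\sqrt5)$, on which both are nontrivial.
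\end{proof}

\begin{corollary}\label{Csymbols}
Let $r\notin S$ be as in Proposition~\ref{Pchoose}, with $k$ large in terms of $f$ and $S$. Then $\psi_p(V)=1$ for every $p\in S-\{5,\ell\}$, and also for $p=\ell$ in case {\rm(c0)}. For $p=5$, and for $p=\ell$ in case {\rm(c1)},
\[
\psi_p(V)=\psi_p\bigl(f(c)/(z_p-c)^n\bigr)^{\pm1}.
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{LZp} and Proposition~\ref{Pmove}. When $s'=1$, the points of $Z_p$ are near $c_s$, where $f_s$ is near $1$. When $s'=2$, the point $z_p$ is near $c$ if $s=1$, and near $\infty$ if $s=2$. This gives the formula, with exponent $1$ or $-1$, respectively.
\end{proof}

\subsection{Separating the reductions}

Let $\ell\equiv3,7\bmod20$ be a prime, with $\ell\geq7$, and fix $s$. If $r$ splits in $\QQ(\sqrt{-5\ell})$, write $[r]$ for the class of a prime above $r$; it is defined up to inversion. Write $[5]$ for the class of the prime above $5$. Both lie in the nonprincipal genus. Also $r$ is inert in $\QQ(\sqrt{-\ell})$, so $\leg r\ell=-1$. Let $\tilde z(r)\in\PP^1(\FF_\ell)$ be the reduction of $z_\ell\in Z(sr)$.

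\begin{lemma}\label{Lseparate}
Let $r\neq r'$ be two such primes. If $\tilde z(r)\in\{\infty,c\}$, then $[r]=[5]$. If $\tilde z(r)=\tilde z(r')\notin\{\infty,c\}$, then $[r]=[r']^{\pm1}$.
\end{lemma}

\begin{proof}
Put $\nu=sr$. In the first case put $r'=1$, and let $\nu'\in\{1,2\}$ satisfy $\tilde z(r)=c_{\nu'}$. In the second case put $\nu'=sr'$. We have $h\in\cH(\nu)$ and $h'\in\cH(\nu')$, each fixed up to $\mu_{10}$ by the Frobenius element $\phi$ at $\ell$. We also have an isomorphism $\iota\colon\tA_h\to\tA_{h'}$. By Lemma~\ref{Lnewton}(3), $\tilde z(r)\neq0$. So by Lemmas~\ref{Laut} and \ref{Ltorsor}, every automorphism of $\tA_{h'}$ is induced by an element of $\mu_{10}^2$.

Let $x\colon\tA_1\to\tA_1\times\tA_2$ be the restriction of $\rho_{h'}^\dagger\iota\rho_h$. By the previous paragraph, $\phi x\in\mu_{10}^2x$. Write $x=(\alpha_1,\alpha_2\theta_\ell)$ with $\alpha_1,\alpha_2\in\cO$. Then $\sigma_\ell(\alpha_i)\in\mu_{10}\alpha_i$. Hence $\alpha_i\bar\alpha_i\in\ZZ$, and the ideal $(\alpha_i)$ is a rational integer times a power of $\beta$. So $\alpha_i\bar\alpha_i$ is a square or $5$ times a square. Computing $x^\dagger x$ gives
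\[
\nu\nu'=d_1a^2+d_2\ell b^2,\qquad a,b\in\ZZ,\quad d_1,d_2\in\{1,5\}.
\]
The prime $r$ divides $\nu\nu'$ exactly once and is inert in $\QQ(\sqrt{-\ell})$, so $d_1\neq d_2$.

Therefore $\nu\nu'$ or $5\nu\nu'$ is the norm of an element of $\ZZ[\sqrt{-5\ell}]$. Since $5\ell\equiv3\bmod4$, an element of even norm in this ring is twice an algebraic integer. Thus $rr'$ or $5rr'$ is the norm of an algebraic integer. Comparing genera, the norm is $5r$ in the first case and $rr'$ in the second, as required.
\end{proof}

\section{Inert primes and binary quadratic forms}\label{Scount}

In this section $j\in\QQ$, and $A=A(j)$ does not have complex multiplication. In particular, $j\neq0,c$. Choose a model $y^5=g(x)$ over $\QQ$. Let $S_0$ be a finite set containing $2,3,5$, the bad primes of this model, and the primes at which $j$ or $j-c$ is not a unit. Take $s=1$ and $f=X-j$. The letter $\fr$ denotes a degree one prime of $F_0$ which is inert in $F$ and not above $S_0$.

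For an inert prime $p\notin S_0$, let $\cR_p$ be the set of $\fr$ for which $v_p(V(\fr))$ is odd. Let $\cB$ be the set of such $p$ for which $\cR_p$ is nonempty. Our goal is to show that the sets $\cR_p$ do not cover the conductors found in Proposition~\ref{Preal}.

\subsection{Quadratic forms}

\begin{lemma}\label{Lform}
Let $p\in\cB$. Then $\Fr^4=-p^2$ on $A$ modulo $p$. There is a positive definite form $Q_p=a_1x^2+2a_2xy+a_3y^2$, with $a_i\in\ZZ$, such that:
\begin{enumerate}
\item $\Delta=a_1a_3-a_2^2$ is a power of $5$ times an odd power of $p$;
\item for each $\fr\in\cR_p$, a value of $Q_p$ on $\cO_0^2$ generates $25\fr$ or $25\sqrt5\,\fr$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\cO$-module $\cL=\Hom_\cO(\tA_1,\tA)$ has rank at most $2$. It carries the totally positive definite Hermitian form $\langle x,y\rangle=y^\dagger x\in\cO$. The Frobenius element $\phi$ acts on it $\sigma_p$-semilinearly, with $\langle\phi x,\phi y\rangle=\sigma_p\langle x,y\rangle$.

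Let $\fr=(\nu)\in\cR_p$. By Proposition~\ref{Pmeet}, there is $h\in\cH(\fr)$ with $\tA_h\simeq\tA$, such that the orbit of $z_h$ under $\phi^2$ has odd length. Since $\phi^2$ inverts $U(\fr)$, it acts as an involution on $\cH(\fr)$. So it fixes $z_h$. Let $x\in\cL$ be the composite $\tA_1\to\tA_h\simeq\tA$. Then $\langle x,x\rangle=\nu$. As $\Aut\tA=\mu_{10}$, we have $\phi^2x\in\mu_{10}x$. After multiplying $x$ by a fifth root of unity, $\phi^2x=\pm x$.

The quotient $\sigma_p(\nu)/\nu$ has odd valuation at $\fr$, so it is not a norm from $F$. Hence $x$ and $\phi x$ are linearly independent. Thus $\cL$ has rank $2$, and $\phi^4$ acts trivially on it. In particular, $A$ is isogenous to $A_0^2$ over $\FF_{p^4}$, which proves the first claim.

For $\ell\neq p$, the module $\cL\otimes\ZZ_\ell$ is saturated in $\Hom_\cO(T_\ell A_1,T_\ell A)$, hence equal to it. So it is isometric to $(\cO^2,H)\otimes\ZZ_\ell$, with $H$ as in Section~\ref{Sunif}. The determinant of $\cL$ is therefore $p^k$ times the square of a unit. Modulo $\sqrt5$, it lies in the square class of $-u\equiv2$. Hence $k$ is odd.

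Let $\cW$ be the subgroup of $\cL$ fixed by $\phi$. By Galois descent, it is a lattice of rank $2$ over $\ZZ$, on which the form takes values in $\ZZ$. Also $5\cL\subset\cW\otimes\cO\subset\cL$, because the different of $F$ divides $5$. Let $Q_p$ be the form on $\cW$. This gives (1). Finally, $5x$ or $5\beta x$ is fixed by $\phi^2$, and so lies in $\cW\otimes\cO_0$. This gives (2).
\end{proof}

\subsection{The set \texorpdfstring{$\cB$}{B} is sparse}

Let $\chi_p$ be the quadratic character of $F_0$ attached to $E_p=F_0(\sqrt{-p})$. Define
\[
\Lambda_p=\sup_{y\geq1}\prod_{N\fl\leq y}\Bigl(1-\frac{\chi_p(\fl)}{N\fl}\Bigr),\qquad \lambda_p=\Lambda_p(\log\log p)^4,
\]
where $\fl$ runs over the primes of $F_0$.

\begin{lemma}\label{Lsparse}
There is $\delta>0$ such that $\sum_{p\in\cB,\,p\leq x}\lambda_p\ll x/(\log x)^{1+\delta}$. In particular, $\sum_{p\in\cB}\lambda_p/p$ converges.
\end{lemma}

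\begin{proof}
We first prove the bound without the weights. Let $G$ be the image of $G_\QQ$ acting on $T_2A$, and let $\mathfrak g$ be its Lie algebra. By Faltings \cite{Fal}, $\mathfrak g$ is reductive, and it is not abelian because $A$ does not have CM. By Lemma~\ref{Lform}, the Frobenius of $p\in\cB$ lies in the set $\mathcal C$ of $\gamma\in G$ such that $\gamma^4$ is scalar.

This set is closed, analytic, and stable under conjugation. It has empty interior. Indeed, an automorphism of finite order of a nonzero semisimple Lie algebra has a nonzero fixed vector \cite{BM}. So each $\gamma\in\mathcal C$ commutes with some nonzero $Y\in[\mathfrak g,\mathfrak g]$, and $\gamma\exp(aY)\notin\mathcal C$ for small $a\neq0$. For a set with these properties, Serre \cite[Theorems~8 and 10]{SerreCh} shows that the number of $p\leq x$ with Frobenius in $\mathcal C$ is $O(x/(\log x)^{1+2\delta})$, for some $\delta>0$.

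It now suffices to show that $\Lambda_p\ll p^{1/4}$ always, and that $\Lambda_p\ll(\log\log x)^2$ for all but $O(x^{1/2})$ primes $p\leq x$. Up to a bounded factor, the product defining $\Lambda_p$ is the product of two partial Euler products, for the Dirichlet characters $\chi$ of $\QQ(\sqrt{-p})$ and $\QQ(\sqrt{-5p})$. By the Siegel--Walfisz theorem, the primes larger than $\exp(p^{1/8})$ contribute a bounded factor. Mertens' theorem then gives the first bound.

For the second, we use \cite[Theorem~12.2]{Mon}. For $a\geq4/5$, the primitive Dirichlet $L$-functions of conductor at most $Q$ have in total $O((Q^2T)^{2(1-a)/a}\log^{14}QT)$ zeros with real part at least $a$ and height at most $T$. Take $a=19/20$, $Q=20x$, and $T=x$. For all but $O(x^{1/2})$ primes $p\leq x$, neither $L$-function has such a zero. The explicit formula then gives
\[
\sum_{\ell\leq y}\chi(\ell)\log\ell\ll(y^{19/20}+y/x)\log^2(xy).
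\]
By partial summation, the primes between $(\log x)^{100}$ and $\exp(x^{1/8})$ contribute a bounded factor. Mertens' theorem handles the smaller primes.
\end{proof}

\subsection{Counting the represented primes}

We need one bound which is uniform in $p$, and one which is relative to the set $\cP$. The implied constants in the next two lemmas are absolute.

\begin{lemma}\label{Lsieve}
Let $p\in\cB$, and let $X$ be large. The number of $\fr\in\cR_p$ with $X/2<N\fr\leq X$ is zero unless $p\ll X$, and is
\[
\ll\frac{\lambda_pX}{p\log(2+X/p)}.
\]
\end{lemma}

\begin{proof}
Take $Q_p$ reduced, so that $a_1\leq a_3$, $a_1a_3\asymp\Delta$, and $a_1x^2+a_3y^2\leq2Q_p(x,y)$ on $\RR^2$. Given $\fr$, choose $(x,y)\in\cO_0^2$ as in Lemma~\ref{Lform}(2). After scaling by a unit, both conjugates of $Q_p(x,y)$ are $O(T)$, where $T=\sqrt X$. We have $y\neq0$, since $a_1x^2$ has valuations of the same parity at $\fr$ and at its conjugate.

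Both conjugates of $y$ are $O(\sqrt{T/a_3})$. So $a_3\ll T$, whence $p\leq\Delta\ll X$, and there are $O(T/a_3)$ choices of $y$. The element $x$ lies in a box of side $B\asymp\sqrt{T/a_1}$. We may take $B\geq2$, and $B\gg(X/\Delta)^{1/4}$.

Fix $y$. For $\fl\nmid10pa_1y$, the congruence $Q_p(x,y)\equiv0\bmod\fl$ has $1+\chi_p(\fl)$ solutions, by Lemma~\ref{Lform}(1). For the values of $x$ being counted, the norm of $Q_p(x,y)$ has no prime factor below $X/2$ other than $5$. Sift these norms by the primes $\ell\leq B^{1/10}$ not dividing $10pa_1Ny$. For $d\leq B$, the points of the box are equidistributed modulo $d$, with error $O(B/d)$ in each class. So Selberg's upper bound sieve \cite{HR} leaves
\[
\ll\frac{B^2\Lambda_p}{\log B}\prod_{\ell\mid a_1Ny}\Bigl(1+\frac4\ell\Bigr)
\]
values of $x$.

The primes dividing $a_1$ contribute $O((\log\log\Delta)^4)$. Those dividing $Ny$ contribute at most $\prod_{\fl\mid y}(1+4N\fl^{-1/2})$. This is bounded on average, since an ideal $\fa$ contains $O(T/(a_3N\fa))$ of the nonzero $y$. The total is
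\[
\ll\frac{X\Lambda_p(\log\log\Delta)^4}{\Delta\log(2+X/\Delta)},
\]
and the lemma follows because $\Delta\geq p$.
\end{proof}

\begin{lemma}\label{Lrelative}
Let $S\supset S_0$, let $\cP$ be as in Proposition~\ref{Preal}, and let $p\in\cB-S$. The primes of $\cP$ lying above $\cR_p$ have upper density $O(\Lambda_p/p)$ relative to $\cP$.
\end{lemma}

\begin{proof}
We have $a_1Q_p(x,y)=N_{E_p/F_0}(a_1x+(a_2+\sqrt{-\Delta})y)$. Let $\fa$ be the ideal $(a_1,a_2+\sqrt{-\Delta})$ of $E_p$. By Gauss's lemma, its relative norm is generated by $a_1\gcd(a_1,2a_2,a_3)$. For $\fr\in\cR_p$, take $(x,y)$ as in Lemma~\ref{Lform}(2), and write $(a_1x+(a_2+\sqrt{-\Delta})y)=\fa\fb$. Then $\fb$ is integral, and its norm is $\fr$ times a power of $\sqrt5$. The prime $\sqrt5$ is inert in $E_p$. So $\fr$ splits in $E_p$, with a prime factor in the class of $\fa^{-1}$.

Let $L$ be the Hilbert class field of $E_p$, and $\cl_p$ its class group. We have shown that the Frobenius of $\fr$ lies in a fixed subset of $\Gal(L/F_0)$ with at most two elements. The field $M'$ of Theorem~\ref{Thecke} is unramified at $p$. So $\Gal(LM'/M')$, viewed inside $\Gal(L/F_0)$, contains all the inertia groups at $p$. As $\Gal(L/F_0)$ is generalized dihedral, these generate a subgroup containing $\cl_p^2$. This has bounded index in $\cl_p$, by genus theory. By Theorem~\ref{Thecke}, the relative density is $O(1/|\cl_p|)$. Finally, the class number formula gives $|\cl_p|\gg pL(1,\chi_p)\geq p/\Lambda_p$.
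\end{proof}

\begin{proposition}\label{Pavoid}
Suppose $S$ contains $S_0$ and all primes up to a sufficiently large bound. Then some prime of $\cP$ lies above an $\fr$ which belongs to no $\cR_p$ with $p\notin S$.
\end{proposition}

\begin{proof}
Consider the primes of $\cP$ with norm in $(X/2,X]$, and let $X\to\infty$. By Lemmas~\ref{Lsparse} and \ref{Lrelative}, the following holds once $S$ is large enough. For every fixed $Y$, the sets $\cR_p$ with $p\notin S$ and $p\leq Y$ account for a proportion at most $1/2+o(1)$ of these primes. Fix such an $S$, and hence $\cP$.

By Lemma~\ref{Lsieve}, the sets $\cR_p$ with $Y<p\leq\sqrt X$ account for
\[
\ll\frac X{\log X}\sum_{p\in\cB,\ p>Y}\frac{\lambda_p}p
\]
of them. For large $Y$, this is a proportion less than $1/4$. For $\sqrt X<p\ll X$, sum over dyadic intervals using Lemmas~\ref{Lsparse} and \ref{Lsieve}. These $p$ account for $O(X\log\log X/(\log X)^{1+\delta})$ primes, which is $o(X/\log X)$.
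\end{proof}

\section{Proof of the main theorem}

For $n\geq2$, let $\Sigma_n$ consist of $2$ and the primes $\ell\equiv3,7\bmod20$ for which $\QQ(\sqrt{-5\ell})$ has class number less than $2n$. This set is finite, by Heilbronn's theorem. These class numbers are even, so the solution of the class number two problem \cite{Stark} gives
\[
\Sigma_2=\{2,3,7,23,47\}.
\]

\begin{theorem}\label{Tmain}
Let $K$ be a number field of degree $n$, and suppose $j=J(t)\in K$. Let $C$ be a model of $C_t$ over $K$.
\begin{enumerate}
\item If $K$ has a real place, then $C$ has supersingular reduction at infinitely many primes.
\item If $K=\QQ$, then $C$ has superspecial reduction at infinitely many primes $p\equiv4\bmod5$.
\item Suppose that $n$ is odd and $t\in K$, or that $N=N_{K/\QQ}(8j-54)$ is nonzero and $(N,5)_\ell=-1$ for some prime $\ell\equiv1\bmod4$. Then $C$ has supersingular reduction at infinitely many primes of residue characteristic $p\equiv\pm2\bmod5$.
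\item Suppose that $n\equiv2\bmod4$, and that every prime of $K$ above $\Sigma_n$ has even residue degree. If $t\in K$, or more generally if $4j-27$ is a square in $K$, then $C$ has supersingular reduction at infinitely many primes.
\end{enumerate}
\end{theorem}

\begin{proof}
If $j=c$, then $A(j)$ is isogenous to $A_0^2$ and all claims are clear. Assume $j\neq c$. Let $S$ be any sufficiently large finite set as in Notation~\ref{Nvalue}. In each part, we find a prime of the required kind not above $S$.

\smallskip
\emph{Part (1).} Replacing $j$ by a conjugate, we may assume that it is real. Apply Propositions~\ref{Preal} and \ref{Pmeet}. The resulting prime $\fp$ is inert in $F$, so it lies above some $p\not\equiv1\bmod5$.

\smallskip
\emph{Part (2).} Suppose first that $A(j)$ has complex multiplication. Take a Galois CM field containing $F$ and the CM fields of the simple factors. The good primes whose Frobenius is complex conjugation are congruent to $4$ modulo $5$, and are supersingular by the Shimura--Taniyama formula.

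Otherwise, choose $\fr$ as in Proposition~\ref{Pavoid}. The prime $\fp$ of Proposition~\ref{Preal} then does not lie above an inert prime. So it lies above some $p\equiv4\bmod5$, which is supersingular by Proposition~\ref{Pmeet}. In both cases, Lemma~\ref{Lnewton}(2) shows that the reduction is superspecial.

\smallskip
In the remaining parts, let $f(X)=N_{K/\QQ}(X-j)$.

\smallskip
\emph{Part (3).} If $n$ is odd and $t\in K$, then $N$ is twice a square by \eqref{Em}, so $(N,5)_5=-1$. It therefore suffices to treat the second hypothesis. Note that $N=(-8)^nf(c)$, and that $\ell$ is either $5$ or inert. Take $s=1$. If $(N,5)_5=-1$, choose $r$ by Proposition~\ref{Pchoose} with (c0), for any odd inert prime of $S$. Otherwise, enlarge $S$ to contain $\ell$, and use (c1).

Let $p=5$, or $p=\ell$ in the second case. Then $(r,5)_p=(-8,5)_p$. So Corollary~\ref{Csymbols} and Lemma~\ref{Lsquare} give
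\[
(V,5)_p=(f(c)r^n,5)_p=(N,5)_p.
\]
The symbols at the other primes of $S$ and at infinity are trivial. So the product over $S\cup\{\infty\}$ is $-1$. By Hilbert reciprocity, $v_p(V)$ is odd for some inert prime $p\notin S$. Now apply Proposition~\ref{Pmeet}.

\smallskip
\emph{Part (4).} By part (1), we may assume that $K$ is totally imaginary. Then $f\geq0$ on $\RR$, so $V>0$. It suffices to choose $s$ and $r$ such that
\begin{equation}\label{Egoal}
\prod_{p\in S}\psi_p(V)\neq1.
\end{equation}
Indeed, Artin reciprocity then gives $p\notin S$ with $\psi_p(V)\neq1$. Thus $p\not\equiv1\bmod5$ and $4\nmid v_p(V)$. As $4\mid2n$, Proposition~\ref{Pmeet} applies.

Write $4j-27=m^2$ with $m\in K$, and put $d=N_{K/\QQ}(m)$. Then $f(c)=(d/2^n)^2$. For either value of $s$, and any $r$ as in Corollary~\ref{Csymbols}, Lemma~\ref{Lsquare} gives
\[
\psi_5(V)=(d,5)_5\,(r,5)_5^{n/2}=-(d,5)_5.
\]
If $(d,5)_5=1$, then \eqref{Egoal} holds with the choice (c0).

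Suppose $(d,5)_5=-1$, so that $\psi_5(V)=1$. By Hilbert reciprocity, there is an inert prime $\ell$ such that $v_\ell(d)$ is odd. Then $\ell\in S$, and some prime of $K$ above $\ell$ has odd residue degree. By hypothesis, $\ell\notin\Sigma_n$. To obtain \eqref{Egoal}, it remains to arrange that
\begin{equation}\label{Egoal2}
v_\ell(f_s(z_\ell))\equiv2\bmod4.
\end{equation}
If $\ell\equiv1\bmod4$, use (c1). Since $v_\ell(z_\ell-c)$ is even by Lemma~\ref{Lsquare}, the valuation in \eqref{Egoal2} is congruent to $2v_\ell(d)$ modulo $4$, as required.

If $\ell\equiv3\bmod4$, then $\ell\geq7$, and the nonprincipal genus of $\QQ(\sqrt{-5\ell})$ has at least $n$ classes. After removing $[5]$, at least $n/2$ remain up to inversion. For either $s$, condition (c3) and Lemma~\ref{Lseparate} therefore provide at least $n/2$ distinct values of $\tilde z(r)$, all different from $\infty$ and $c$. At most $n/2-1$ primes of $K$ above $\ell$ have even residue degree. So we can choose $r$ such that $\tilde z(r)$ differs from the reduction of $j$ at each of them.

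At a prime of odd residue degree, the two reductions differ automatically. Indeed, $4\tilde z(r)-27$ is a nonsquare there, by Lemma~\ref{Lsquare} and $\leg r\ell=-1$, while $4j-27$ is a square. Hence $w(z_\ell-j)=\min(0,w(j))$ for every prime $w$ of $K$ above $\ell$. Write $(m)=\fa/\fb$, with $\fa$ and $\fb$ coprime integral ideals. Then
\[
v_\ell(f_1(z_\ell))=-2v_\ell(N\fb)\quad\text{if }s=1,\qquad
v_\ell(f_2(z_\ell))=-2v_\ell(N\fa)\quad\text{if }s=2.
\]
Since $v_\ell(N\fa)-v_\ell(N\fb)=v_\ell(d)$ is odd, one choice of $s$ gives \eqref{Egoal2}. This completes the proof.
\end{proof}

Theorem~\ref{Tintro} follows from parts (2), (3), and (4), together with Lemma~\ref{Lnewton}(1). Part (2) and Lemma~\ref{Lnewton}(2) also give the following.

\begin{corollary}
Let $a,b\in\QQ$ with $a(4a^3+27b^2)\neq0$. For infinitely many primes $p$, the genus $4$ curve $y^5=x^3+ax+b$ attains the Hasse--Weil upper bound over $\FF_{p^2}$.
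\end{corollary}

\end{document}
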